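\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\co}{\mathcal O}
\newcommand{\fn}{\mathfrak n}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathrm{N}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{BigThm}{Theorem}
\newtheorem{BigCor}[BigThm]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\renewcommand{\labelenumi}{(\alph{enumi})}
\renewcommand{\theBigThm}{\Alph{BigThm}}

\begin{document}

\title{Curves on Picard modular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Picard modular surfaces of an imaginary quadratic field are the quotients of the complex two-ball by the unitary groups of self-dual Hermitian lattices. They are known to be of general type with finitely many exceptions. We prove that for all but finitely many fields their Baily-Borel compactifications are Kobayashi hyperbolic, and that the genus of every curve on them is at least a fixed power of the discriminant. No level structure is imposed and no curves are excluded. As corollaries we determine the minimal models of these surfaces, and bound the imaginary quadratic multiplications of principally polarized abelian threefolds over complex function fields.
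\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\C$ be an imaginary quadratic field of discriminant $-D$, with ring of integers $\co$. Let $V$ be a $K$-vector space with a Hermitian form $\langle\ ,\ \rangle$ of signature $(2,1)$, fix a self-dual $\co$-lattice $L\subset V$, and let $\Gamma$ be the unitary group of $L$. The negative lines in $V_\C=V\otimes_K\C$ form a complex two-ball $\B$, and the \emph{Picard modular surface}
$$
X=\Gamma\backslash\B
$$
parametrizes principally polarized abelian threefolds with an action of $\co$ of signature $(2,1)$ and with homology lattice $L$. Adding finitely many cusps gives the Baily-Borel compactification $X^*$, a normal projective surface. Each positive $K$-line $\ell\subset V$ determines a disc in $\B$, consisting of the negative lines orthogonal to $\ell$. The closure of its image in $X^*$ is called a \emph{special curve}. The K\"ahler form
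$$
\omega=-dd^c\log|\langle z,z\rangle|
$$
on $\B$ is $\Gamma$-invariant, and for an irreducible curve $C\subset X^*$ we set $\deg C=\int_C\omega$. The geometric genus of $C$ is denoted $g(C)$.

The birational classification of Picard modular surfaces was undertaken by Holzapfel and Feustel \cite{feustel,holzapfel}, who showed for the standard lattice that only finitely many fail to be of general type. The next step of the classification is to find the minimal models, and for this one must know which rational curves the surfaces contain. For Hilbert modular surfaces this step is the subject of the conjecture of Hirzebruch, Van de Ven, and Zagier \cite[Chapter VII]{vdG}. For the surfaces $X^*$ we are not aware of an answer for any infinite set of fields. A second problem comes from Lang's conjectures, which predict that whenever $X^*$ is of general type its rational, elliptic, and entire curves lie in a proper closed subset. What is this subset? Our main result is that, for large $D$, it is empty.

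\begin{BigThm}\label{BT}
There is an effectively computable absolute constant $D_0$ such that the following hold whenever $D\ge D_0$.
\begin{enumerate}
\item Every irreducible curve $C\subset X^*$ satisfies $g(C)\ge D^{1/300}$.
\item If $C$ is not special then
$$
2g(C)-2\ge \big(2-D^{-1/250}\big)\deg C .
$$
\item The surface $X^*$ is Kobayashi hyperbolic.
\end{enumerate}
\end{BigThm}

The inequality in (b) has no term for the cusps or for the fixed points of $\Gamma$. It should be compared with the equality $2g(C)-2=2\deg C$ for a totally geodesic curve in a smooth compact ball quotient.

\begin{BigCor}\label{BC1}
Suppose $D\ge D_0$, and let $\Gamma'\subset\Gamma$ be any subgroup of finite index, for example $\Gamma$ itself. The minimal resolution of the Baily-Borel compactification of $\Gamma'\backslash\B$ is a minimal surface of general type. Its only rational and elliptic curves are the curves of the resolution.
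\end{BigCor}

Coleman has conjectured that abelian varieties of given dimension over number fields of given degree have only finitely many endomorphism rings; see \cite{BFGR}. Theorem \ref{BT} gives a case of the geometric analogue, with a bound polynomial in the genus of the base.

\begin{BigCor}\label{BC2}
Let $A$ be a non-isotrivial principally polarized abelian threefold over the function field of a complex curve of genus $g$. If $\co$ acts on $A$ in such a way that the Rosati involution induces complex conjugation, then $D\le\max\{D_0,g^{300}\}$.
\end{BigCor}

We stress that the finitely many fields with $D<D_0$ are not treated, and that the constant $D_0$ produced by the proof is very large. The self-duality of $L$ cannot be dropped. Give $\Z^2\otimes\co$ the Hermitian form obtained by multiplying the standard alternating form by $\sqrt{-D}$. The unitary group of $\co\oplus(\Z^2\otimes\co)$ then contains $\SL_2(\Z)$, and the corresponding surface contains a rational curve for every $D$. Serre's tensor construction puts rational curves on Hilbert modular surfaces in the same way. Rational curves can occur even on smooth toroidal compactifications of ball quotients, as in the examples of Hirzebruch \cite{hirzebruch} and of Memariansorkhabi-Yeung \cite{MY}.

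Hyperbolicity at large \emph{level} goes back to Nadel \cite{nadel}, with genus and gonality bounds due to Hwang-To \cite{HT06}. At level one the group has torsion, and Rousseau-Touzet \cite{RT} and Cadorel-Diverio-Guenancia \cite{CDG} obtain, for certain singular quotients, results valid outside an exceptional set. The work closest to ours in method is that of Bakker-Tsimerman \cite{BT16,BT18}. They bound the incidence of a curve with elliptic points and cusps by combining the volume estimates of Hwang-To \cite{HT02} with the principle that special points either repel one another or lie on a common special curve.

The difficulty in our case is that $\Gamma$ contains reflections, and that their mirrors do not repel one another: they may cross, and may crowd into a cusp, however large $D$ is. What we show in \S\ref{S:lines} is that the mirrors near a given point all come from a \emph{real} form of $V_\C$. The reason is that their cyclic products, in the sense of Vinberg \cite{vinberg}, are small elements of $\co$ and so lie in $\Z$. There are then few enough of them that a sum of truncated Green functions, in the style of Kudla \cite{kudla}, is nearly plurisubharmonic. This sum is constructed in \S\ref{S:weight}. In \S\ref{S:curves} we use it, as Nadel uses modular forms, to modify $\omega$ to a negatively curved pseudo-metric which extends across the fixed points and the cusps.

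\subsection{Notation}

Throughout the paper $D$ is assumed to be larger than a suitable absolute constant, and
$$
M=D^{1/250},\qquad T=M^{25},\qquad H=T^3 .
$$
The constants implied by $\ll$ and $O(\ )$ are absolute and effective unless we say otherwise. Hermitian forms are linear in the first variable. We normalize $dd^c=\frac{i}{2\pi}\partial\overline\partial$. Unless coordinates have been specified, a point $z\in\B$ is represented by a vector with $\langle z,z\rangle=-1$. The distance on $\B$ is given by $\cosh d(z,z')=|\langle z,z'\rangle|$. A \emph{line} is a one-dimensional $K$-subspace of $V$.


\section{Lines in a Hermitian lattice}
\label{S:lines}

The size of $D$ will be exploited through the implication
\begin{equation}\label{small}
\alpha\in\co,\quad |\alpha|<\sqrt D/2 \quad\implies\quad \alpha\in\Z .
\end{equation}

\subsection{Invariants of lines}

Given a line $\ell$, write $L\cap\ell=\mathfrak a v$ with $v\in V$ and $\mathfrak a$ a fractional ideal. The vector $v_\ell=\Nm(\mathfrak a)^{1/2}v\in V_\C$ is determined by $\ell$ up to a \emph{phase}, by which we mean a complex number of absolute value one. The quantities
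$$
p_\ell=\langle\,\cdot\,,v_\ell\rangle v_\ell\in\End_K(V),\qquad
n(\ell)=\langle v_\ell,v_\ell\rangle,\qquad
t_\ell(z)=|\langle z,v_\ell\rangle|^2
$$
do not depend on the phase.

\begin{Lem}\label{Lem:integrality}\
\begin{enumerate}
\item For $\lambda\in\C$, the map $\lambda p_\ell$ preserves $L$ if and only if $\lambda\in\co$.
\item For any lines $\ell_1,\ldots,\ell_k$ the cyclic product
$$
\langle v_{\ell_1},v_{\ell_2}\rangle\langle v_{\ell_2},v_{\ell_3}\rangle\cdots\langle v_{\ell_k},v_{\ell_1}\rangle
$$
lies in $\co$. In particular $n(\ell)$ and $|\langle v_\ell,v_{\ell'}\rangle|^2$ are integers.
\end{enumerate}
\end{Lem}

\begin{proof}
As $\mathfrak av$ is a direct summand of the self-dual lattice $L$, we have $\langle L,v\rangle=\overline{\mathfrak a}^{-1}$. Thus $p_\ell(L)=\mathfrak av=L\cap\ell$, which proves (a). The product in (b) is the trace of $p_{\ell_k}\cdots p_{\ell_1}\in\End_\co(L)$.
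\end{proof}

Each $z\in\B$ determines a positive definite Hermitian form
$$
\|y\|^2=\langle y,y\rangle+2|\langle y,z\rangle|^2
$$
on $V_\C$, which satisfies $|\langle y,y'\rangle|\le\|y\|\,\|y'\|$. Since $t_\ell(z)+n(\ell)\ge0$, the operator norm of $p_\ell$ is
\begin{equation}\label{majorant}
\|p_\ell\|=\|v_\ell\|^2=n(\ell)+2t_\ell(z)\ge\max\{|n(\ell)|,t_\ell(z)\}.
\end{equation}
The $p_\ell$ are distinct points of the lattice $\End_\co(L)$. Hence, as $z$ ranges over a compact set, only finitely many lines have $n(\ell)$ and $t_\ell(z)$ below a given bound.

\begin{Def}
A line is \emph{marked} if $|n(\ell)|\le M$. If $n(\ell)>0$ let $\B_\ell$ be the disc $t_\ell=0$. If $n(\ell)<0$ let $\B_\ell$ be the point of $\B$ determined by $\ell$, which is the locus $t_\ell+n(\ell)=0$. Set
\begin{align*}
\B^\circ&=\B\smallsetminus\bigcup_{0<|n(\ell)|\le M}\B_\ell,\\
W&=\{z\in\B\mid t_\ell(z)\le 2M\text{ for some marked line }\ell\}.
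\end{align*}
\end{Def}

\subsection{Cusps}
\label{SS:cusps}

For an isotropic line $\fn$ set $h_\fn=1/t_\fn$, and let $h(z)$ be the maximum of $h_\fn(z)$ over all isotropic lines. Distinct isotropic lines are not orthogonal, and so
$$
1\le|\langle v_\fn,v_{\fn'}\rangle|^2\le 4\,t_\fn(z)\,t_{\fn'}(z).
$$
Therefore at most one $\fn$ satisfies $h_\fn(z)>2$.

Fix $\fn$, and extend $e=v_\fn$ to a basis $e,w,e'$ of $V_\C$ in which $e'$ is isotropic, $\langle e,e'\rangle=-1$, and $w$ is a unit vector orthogonal to $e$ and $e'$. In the coordinates $\tau e+xw+e'$ on $\B$ we have
\begin{equation}\label{cusp coordinates}
h_\fn=2\,\mathrm{Re}(\tau)-|x|^2,\qquad
\omega=-dd^c\log h_\fn=\frac{dd^c|x|^2}{h_\fn}+\frac{dh_\fn\wedge d^ch_\fn}{h_\fn^2}.
\end{equation}
Every line $\ell\subset\fn^\perp$ other than $\fn$ is positive, and we may take $v_\ell=n(\ell)^{1/2}(w+\overline{x}_\ell e)$. The number $x_\ell\in\C$ determines $\ell$, and
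\begin{equation}\label{pencil t}
t_\ell=n(\ell)\,|x-x_\ell|^2/h_\fn .
\end{equation}

\begin{Lem}\label{Lem:pencil}
Fix $x\in\C$, a positive integer $n$, and a real number $R>0$ with $nR\le D$. The number of lines $\ell\subset\fn^\perp$ with $n(\ell)=n$ and $n|x-x_\ell|^2\le R$ is $O(1+\sqrt{nR})$. If there are two such lines then $nR\ge1/4$.
\end{Lem}

\begin{proof}
Call a lattice in $\C$ \emph{normalized} if it is a phase times $\Nm(\mathfrak c)^{-1/2}\mathfrak c$ for a fractional ideal $\mathfrak c$. Such a lattice has covolume $\sqrt D/2$, and its nonzero vectors have length at least one. A disc of radius $\rho$ therefore contains $O(1+\rho+\rho^2/\sqrt D)$ points of any of its cosets.

By the definition of $v_\fn$, the module $L\cap\fn$ is a normalized lattice times $e$. The rank one module $\Lambda=(L\cap\fn^\perp)/(L\cap\fn)$ is self-dual, and so is a normalized lattice times the image of $w$. It follows that $\Hom_\co(\Lambda,L\cap\fn)$ is a normalized lattice times the map $w\mapsto e$.

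If $\ell,\ell'\subset\fn^\perp$ and $n(\ell)=n(\ell')=n$, then $p_\ell-p_{\ell'}$ induces the element
$$
w\mapsto n(\overline x_\ell-\overline x_{\ell'})e
$$
of $\Hom_\co(\Lambda,L\cap\fn)$. Thus the numbers $n\overline x_\ell$ lie in one coset of a normalized lattice. Those to be counted lie in a disc of radius $\sqrt{nR}\le\sqrt D$, and both claims follow.
\end{proof}

\subsection{Isometries of small displacement}

As $\co^\times=\{\pm1\}$, the group which acts faithfully on $\B$ is $\Gamma/\{\pm1\}$.

\begin{Lem}\label{Lem:displacement}
Suppose $z\in\B$ and $\gamma\in\Gamma\smallsetminus\{\pm1\}$.
\begin{enumerate}
\item If $e^{d(z,\gamma z)}\le M/6$ then $z\in W$.
\item If $\gamma z=z$ then $z\notin\B^\circ$, and $\gamma$ has order at most six in $\Gamma/\{\pm1\}$.
\end{enumerate}
\end{Lem}

\begin{proof}
After replacing $\gamma$ by $-\gamma$ if necessary we may assume $\det\gamma=1$. Set $R=e^{d(z,\gamma z)}$. By the Cartan decomposition $R=\|\gamma\|=\|\gamma^{-1}\|$. In both parts of the lemma $R\le M/6$, so the trace $a$ of $\gamma$ satisfies $|a|\le3R<\sqrt D/2$ and lies in $\Z$ by (\ref{small}). The trace of $\gamma^{-1}$ is $\overline a=a$, and so the characteristic polynomial of $\gamma$ is
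$$
(Y-1)\big(Y^2-(a-1)Y+1\big).
$$
Consider the self-adjoint endomorphism
$$
y=\gamma+\gamma^{-1}-(a-1)\in\End_\co(L).
$$
It has trace $3-a$ and norm $\|y\|\le6R\le M$. Moreover $\gamma y$ is the adjugate of the singular matrix $1-\gamma$, so $y$ has rank at most one.

If $y\ne0$ then $y=\lambda p_\ell$ for some line $\ell$. If $y=0$ then $\gamma-1$ has rank one. Its kernel is the orthogonal complement of its image, and so $\gamma-1=\lambda p_\ell$ for some line $\ell$. In either case Lemma \ref{Lem:integrality} shows that $|\lambda|\ge1$, whence $\|p_\ell\|\le M$. Part (a) now follows from (\ref{majorant}).

If $\gamma z=z$ then $\gamma$ has finite order. Its eigenvalues are $1,\zeta,\zeta^{-1}$ with $\zeta\ne1$ and
$$
\zeta+\zeta^{-1}=a-1\in\{-2,-1,0,1\},
$$
so its order is $2$, $3$, $4$, or $6$. If $\ell$ is the eigenline of eigenvalue $1$ then $y=\lambda p_\ell$ with $\lambda\in\Z$, and taking traces shows $0<|n(\ell)|\le 3-a\le4$. The eigenvector $z$ either spans $\ell\otimes_K\C$ or is orthogonal to $\ell$. In both cases $z\in\B_\ell$.
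\end{proof}

\subsection{Counting nearby lines}

In this subsection we fix $z\in\B$ and an integer $n$ with $|n|\le M$, and set
$$
\Sigma=\{\ell\mid n(\ell)=n,\ t_\ell(z)\le T\}.
$$
A \emph{real form} of $V_\C$ is a real subspace $V_0$ on which the Hermitian form is real valued and for which $V_\C=V_0\oplus iV_0$.

\begin{Lem}\label{Lem:real form}
If the lines of $\Sigma$ span a nondegenerate subspace of $V$, then phases can be chosen so that the vectors $v_\ell$, for $\ell\in\Sigma$, all lie in one real form of $V_\C$.
\end{Lem}

\begin{proof}
Every $\ell\in\Sigma$ has $\|v_\ell\|^2\le3T$. A cyclic product of length at most four formed from $\Sigma$ therefore has absolute value at most $(3T)^4<\sqrt D/2$. By Lemma \ref{Lem:integrality} and (\ref{small}) it is real.

Make $\Sigma$ into a graph by joining two lines when they are not orthogonal. The connected components span mutually orthogonal subspaces, each of which is nondegenerate because their sum is. It suffices to find a suitable real form of each of these subspaces, for we may then add any real form of the orthogonal complement. So assume that $\Sigma$ is connected.

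We may choose a basis $v_1,\ldots,v_r$ of the span from among the $v_\ell$ in such a way that each $v_j$ with $j>1$ is joined to an earlier one. Indeed, suppose the vectors already chosen span a proper subspace. By connectedness some member of $\Sigma$ outside that subspace is joined to a member inside it, and hence to one of the chosen vectors. We obtain a tree on $r\le3$ vertices, and choose phases so that the inner products along its edges are real. These are nonzero. If $r=3$ the remaining inner product is also real, because the cyclic product of $v_1,v_2,v_3$ is real.

Now let $v=v_\ell$ for any other $\ell\in\Sigma$. Form the cycle which goes from $v$ to $v_i$, follows the tree to $v_j$, and returns to $v$. It has length at most four, and so $\langle v,v_i\rangle\langle v_j,v\rangle$ is real for all $i$ and $j$. We may therefore choose the phase of $v$ so that every $\langle v,v_i\rangle$ is real. The Gram matrix of the $v_i$ is real and invertible, so $v$ lies in their real span.
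\end{proof}

\begin{Prop}\label{Prop:count}
If $h(z)\le H$ then
$$
|\Sigma|\ll M^2\sqrt T\,\big(\log T+\sqrt{h(z)}\big).
$$
\end{Prop}

\begin{proof}
As $MTH\le D$, Lemma \ref{Lem:pencil} and (\ref{pencil t}) show that for each isotropic line $\fn$ the number of members of $\Sigma$ in $\fn^\perp$ is
\begin{equation}\label{one pencil}
O\big(1+\sqrt{MTh_\fn(z)}\big).
\end{equation}
Every degenerate subspace of $V$ lies in some $\fn^\perp$. We may therefore assume that $\Sigma$ spans a nondegenerate subspace, and let $V_0$ be the real form of Lemma \ref{Lem:real form}.

Write $z=a+ib$ with $a,b\in V_0$. After multiplying $z$ by a phase we may assume that $\langle a,b\rangle=0$ and $\langle a,a\rangle<0$. Then $\langle b,b\rangle\ge0$, and so $\langle a,a\rangle\le-1$. Choose coordinates $(r\cos\theta,r\sin\theta,s)$ on $V_0$ in which the quadratic form is $r^2-s^2$ and $a$ lies on the $s$-axis. Every $v\in V_0$ satisfies
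$$
s^2\le\langle v,a\rangle^2\le|\langle v,z\rangle|^2 .
$$
By changing signs we may assume $s\ge0$ for all vectors considered.

Call an isotropic line $\fn$ \emph{real} if $v_\fn\in V_0$ for some choice of phase. Two distinct real isotropic lines with $t_\fn(z),t_{\fn'}(z)\le U$ satisfy
$$
1\le|\langle v_\fn,v_{\fn'}\rangle|=ss'\big(1-\cos(\theta-\theta')\big)\le U(\theta-\theta')^2/2 .
$$
It follows that
\begin{equation}\label{real cusps}
\#\{\fn\text{ real}\mid t_\fn(z)\le U\}\ll1+\sqrt U .
\end{equation}
This proves the proposition when $n=0$.

Suppose $n\ne0$. For $\ell\in\Sigma$ the coordinates of $v_\ell$ have the form
$$
(r,s)=\sqrt n\,(\cosh\alpha,\sinh\alpha)\quad\text{or}\quad(r,s)=\sqrt{-n}\,(\sinh\alpha,\cosh\alpha),
$$
according to the sign of $n$, with $\alpha\ge0$ and $e^\alpha\ll\sqrt T$. For two such vectors
$$
\langle v,v'\rangle=n\cosh(\alpha-\alpha')-rr'\big(1-\cos(\theta-\theta')\big),\qquad rr'\le|n|e^{\alpha+\alpha'}.
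$$
Cut the range of $\alpha$ into intervals of length $c/M$. Over the interval beginning at $\alpha_0$, cut the range of $\theta$ into arcs of length at most $ce^{-\alpha_0}/M$. If $c$ is a small enough absolute constant then this produces $O(M^2\sqrt T)$ cells, and any two vectors in one cell satisfy $|\langle v,v'\rangle^2-n^2|<1$. By Lemma \ref{Lem:integrality}, two distinct members of $\Sigma$ in one cell have $\langle v,v'\rangle^2=n^2$. They therefore span a degenerate plane $\fn^\perp$.

Call an isotropic line $\fn$ \emph{crowded} if $\fn^\perp$ contains two members of $\Sigma$. We have shown that all but $O(M^2\sqrt T)$ members of $\Sigma$ lie in $\fn^\perp$ for a crowded $\fn$. A crowded line is real, since it is the radical of a plane spanned by two vectors of $V_0$. By Lemma \ref{Lem:pencil} it has $h_\fn(z)\ge1/(4MT)$, so (\ref{one pencil}) is $O(\sqrt{MTh_\fn(z)})$.

For $\eta\le1$, the bound (\ref{real cusps}) shows that $O(\eta^{-1/2})$ crowded lines satisfy $\eta\le h_\fn(z)\le2\eta$. At most one satisfies $h_\fn(z)>2$. Summing over dyadic $\eta$ gives
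$$
\sum_{\fn\ \mathrm{crowded}}\sqrt{MTh_\fn(z)}\ll\sqrt{MT}\,\big(\log T+\sqrt{h(z)}\big),
$$
which completes the proof.
\end{proof}


\section{Construction of a weight function}
\label{S:weight}

Our goal in this section is a $\Gamma$-invariant function $\Phi\le0$ on $\B^\circ$ which tends to $-\infty$ along the marked loci and at the cusps, and for which $dd^c\Phi\ge-\omega/M$.

\subsection{The contribution of one line}

\begin{Lem}\label{Lem:eigenvalues}
Let $\ell$ be a line and abbreviate $n=n(\ell)$ and $t=t_\ell$. Let $G$ be a smooth function on the interval $t>\max\{0,-n\}$, and set $q(t)=t(t+n)G'(t)$. The eigenvalues of $dd^cG(t)$ relative to $\omega$ are
$$
\frac{q(t)}{t+n}\qquad\text{and}\qquad q'(t).
$$
\end{Lem}

\begin{proof}
Choose ball coordinates $\zeta$ centered at the point in question, and write $v_\ell=(v',v_3)\in\C^2\oplus\C$. Then
$$
t=\frac{|\langle\zeta,v'\rangle-\overline v_3|^2}{1-|\zeta|^2}.
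$$
Hence $dd^c\log t=\omega$. At the origin the form $d\log t\wedge d^c\log t$ has eigenvalues $0$ and $|v'|^2/|v_3|^2=(t+n)/t$. If $P=tG'(t)=q/(t+n)$ then
\begin{equation}\label{chain rule}
dd^cG(t)=P\,dd^c\log t+tP'\,d\log t\wedge d^c\log t ,
\end{equation}
and the eigenvalues of this form are $P$ and $P+(t+n)P'=q'$.
\end{proof}

Fix, independently of $D$, a smooth function $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$. For $|n|\le M$ and $t>\max\{0,-n\}$ define
$$
q(t)=6M\,\chi(t/T)\,(1+t^{1/4}),\qquad
G_n(t)=-\int_t^\infty\frac{q(s)\,ds}{s(s+n)} .
$$
Thus $G_n\le0$, and $G_n(t)=0$ for $t\ge T$.

\begin{Lem}\label{Lem:one line}
Let $\ell$ be a marked line, and set $n=n(\ell)$. The following hold on $\B^\circ$.
\begin{enumerate}
\item We have $dd^cG_n(t_\ell)\ge-O(MT^{-3/4})\,\omega$.
\item Where $t_\ell\le2M$ we have $dd^cG_n(t_\ell)\ge\omega$.
\item If $\ell=\fn$ is isotropic then, where $h_\fn\ge1$ and in the coordinates of \S\ref{SS:cusps},
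$$
dd^cG_0(t_\fn)\ge6M\,dd^c|x|^2+\tfrac32Mh_\fn^{3/4}\,\omega .
$$
\end{enumerate}
\end{Lem}

\begin{proof}
We apply Lemma \ref{Lem:eigenvalues}. Part (a) holds because $q\ge0$ and $q'\ge-O(MT^{-3/4})$. If $t\le2M$ then $q/(t+n)\ge2$ and $q'=\frac32Mt^{-3/4}\ge1$, which gives (b).

If $h_\fn\ge1$ then $G_0(t_\fn)$ differs by a constant from
$$
-6Mh_\fn-8Mh_\fn^{3/4}.
$$
By (\ref{cusp coordinates}) the first term contributes $6M\,dd^c|x|^2$. The second corresponds to $q=6Mt^{1/4}$, and so has eigenvalues $6Mh_\fn^{3/4}$ and $\frac32Mh_\fn^{3/4}$.
\end{proof}

\subsection{The sum over all marked lines}

Deep in a cusp the number of marked lines with $t_\ell\le T$ is unbounded. To keep the number of terms under control we freeze the terms at height $2H$. Fix a smooth function $\kappa:[0,\infty)\to[1,\infty)$, again independently of $D$, with $\kappa(s)=1$ for $s\le1$ and $\kappa(s)=s$ for $s\ge2$. The function $k(z)=\kappa(h(z)/H)$ is smooth on $\B$, because $h$ is smooth wherever $h>2$. Define
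$$
\Phi=\sum_{n(\ell)=0}G_0(t_\ell)+\sum_{0<|n(\ell)|\le M}G_{n(\ell)}(k\,t_\ell).
$$
The sums are locally finite. Thus $\Phi$ is a smooth $\Gamma$-invariant function on $\B^\circ$, and $\Phi\le0$.

\begin{Prop}\label{Prop:weight}
The function $\Phi$ has the following properties.
\begin{enumerate}
\item We have $dd^c\Phi\ge-\omega/M$ on $\B^\circ$, and $dd^c\Phi\ge\omega/2$ on $\B^\circ\cap W$.
\item If $z_0\in\B\smallsetminus\B^\circ$ then $\Phi(z)-12\log d(z,z_0)$ is bounded above near $z_0$.
\item Where $h\ge1$ we have $\Phi\le-6M(h-1)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Every term of $\Phi$ is nonpositive, so for (b) and (c) we may discard all terms but one. Note that $q(t)\ge6M$ for $t\le T/2$. If $n>0$ it follows that $G_n(t)-6\log t$ is bounded above as $t\to0$. If $n<0$ it follows that $G_n(t)-6\log(t+n)$ is bounded above as $t\to-n$. In these two cases the smooth nonnegative functions $t_\ell$ and $t_\ell+n$, respectively, vanish to second order on $\B_\ell$. We will see below that $k=1$ near $\B_\ell$ when $n<0$. This proves (b), and (c) is the inequality $G_0(t)\le-6M\int_t^1s^{-2}\,ds$.

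For (a), suppose first that $h(z)\le H$. Here $k=1$, and all derivatives of $k$ vanish. Summing Proposition \ref{Prop:count} over $n$ bounds the number of terms which contribute to $dd^c\Phi$ at $z$. By Lemma \ref{Lem:one line}(a), the total contribution of any subset of the terms is at least $-\epsilon\omega$, where
$$
\epsilon\ll MT^{-3/4}\cdot M^3\sqrt T\,(\log T+\sqrt h)=M^{-9/4}(\log T+\sqrt h).
$$
As $D$ is large, $\epsilon\le M^{-1}\max\{1,\sqrt h\}$. If $h\le1$ this proves the first inequality of (a), and the second follows by treating one term separately using Lemma \ref{Lem:one line}(b). If $1\le h\le H$ then Lemma \ref{Lem:one line}(c) gives
$$
dd^c\Phi\ge\big(\tfrac32Mh^{3/4}-M^{-1}\sqrt h\big)\,\omega\ge\omega .
$$

Now suppose that $h=h_\fn\ge H$. If $\ell$ is marked and $t_\ell\le T$ then
$$
|\langle v_\ell,v_\fn\rangle|^2\le\|v_\ell\|^2\|v_\fn\|^2\le6T/H<1,
$$
and so $\ell\subset\fn^\perp$ by Lemma \ref{Lem:integrality}. In particular $\ell$ is not negative, as was claimed above. Using (\ref{pencil t}), every term of $\Phi$ other than $G_0(t_\fn)$ which is nonzero in this region has the form $G_n(u)$ with
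$$
1\le n\le M,\qquad u=\frac{n\mu\,|x-x_\ell|^2}{H},\qquad\mu=\frac{\kappa(h/H)}{h/H}.
$$
We have $1/2\le\mu\ll1$, and $\mu=1$ when $h\ge2H$. A term contributes only if $n|x-x_\ell|^2\le2TH$. As $2MTH\le D$, Lemma \ref{Lem:pencil} shows that the number of contributing terms is
$$
O\big(M^{3/2}\sqrt{TH}\big)=O\big(M^{3/2}T^2\big).
$$

We estimate each term using (\ref{chain rule}), with $u$ in place of $t$. The function $P(u)=q(u)/(u+n)$ satisfies
$$
0\le P(u)\ll M,\qquad uP'(u)\ge-O(M)\min\{1,u\}.
$$
Since $\log\mu$ is a function of $\log h$ with bounded first and second derivatives, (\ref{cusp coordinates}) shows that $dd^c\log\mu$ and $d\log\mu\wedge d^c\log\mu$ are both $O(\omega)$. Therefore, on $\B^\circ$,
$$
dd^c\log u\ge-O(1)\,\omega,\qquad
d\log u\wedge d^c\log u\le\frac{2\,dd^c|x|^2}{|x-x_\ell|^2}+O(1)\,\omega .
$$
Combining these with $u/|x-x_\ell|^2\ll M/H$ gives
$$
dd^cG_n(u)\ge-O(M^2/H)\,dd^c|x|^2-O(M)\,\omega .
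$$
Summing over the terms and adding the estimate of Lemma \ref{Lem:one line}(c), we find
$$
dd^c\Phi\ge\big(6M-O(M^{7/2}T^{-1})\big)\,dd^c|x|^2+\big(\tfrac32MT^{9/4}-O(M^{5/2}T^2)\big)\,\omega .
$$
As $T=M^{25}$ and $D$ is large, the right hand side is at least $\omega$.
\end{proof}


\section{Curves on the compactified surface}
\label{S:curves}

Set $X^\circ=\Gamma\backslash\B^\circ$ and $Z=X^*\smallsetminus X^\circ$. By reduction theory there are finitely many $\Gamma$-orbits of marked lines, so $Z$ is a finite union of special curves and points. By Lemma \ref{Lem:displacement}(b) the map $\B^\circ\to X^\circ$ is an unramified covering. The function $\Phi$ gives no information about curves inside $Z$, and we deal with these first.

\subsection{Special curves}

We will use the following theorem of Zograf. Let $\Delta$ be a Fuchsian group of finite covolume which contains a congruence subgroup of the norm one group of an indefinite quaternion algebra over $\Q$. If the compactified quotient has genus $g$ then, in curvature $-1$,
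\begin{equation}\label{zograf}
\mathrm{area}(\Delta)\le\frac{128\pi}{3}\,(g+1).
\end{equation}
This is the eigenvalue inequality of \cite{zograf} combined with the bound $\lambda_1\ge3/16$ of Selberg and Jacquet-Langlands \cite{vigneras}; see also \cite{LMR}.

\begin{Prop}\label{Prop:special}
Every special curve $C\subset X^*$ satisfies $g(C)\ge\sqrt D/3000$.
\end{Prop}

\begin{proof}
Let $C$ come from the positive line $\ell$, and let $\Delta$ be the group of automorphisms of $\B_\ell$ induced by the stabilizer of $\ell$ in $\Gamma$. A general point of $\B_\ell$ lies on no other $\Gamma$-translate of $\B_\ell$, and so $\Delta\backslash\B_\ell$ is birational to $C$.

The group $\mathbf G=\mathrm{SU}(\ell^\perp)$ is the norm one group of an indefinite quaternion algebra $Q$ over $\Q$. Let it act trivially on $\ell$, and let $U_p\subset\mathbf G(\Q_p)$ be the stabilizer of $L\otimes\Z_p$. The congruence subgroup
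$$
\Gamma_1=\mathbf G(\Q)\cap\prod_pU_p
$$
has image of index at most two in $\Delta$, because $\co^\times=\{\pm1\}$. Choose a maximal order $\mathcal R\subset Q$ whose local norm one groups satisfy $U_p\subset\mathcal R_p^1$ for all $p$. Strong approximation and Eichler's area formula give
$$
\mathrm{area}(\Delta)\ge\frac14\cdot\frac\pi3\prod_{p\mid\mathrm{disc}(Q)}(p-1)\ \prod_p\,[\mathcal R_p^1:U_p].
$$

Suppose $p\ge5$ divides $D$, and let $\mathfrak p$ be the prime of $\co$ above $p$. As $L$ is self-dual, $L/\mathfrak pL$ is a nondegenerate quadratic space of dimension three over $\F_p$. The group $U_p$ fixes a nonzero vector of this space, coming from $L\cap\ell$. The stabilizer of a nonzero vector in $\mathrm O_3(\F_p)$ is solvable, and the kernel of reduction modulo $\mathfrak p$ is a pro-$p$ group. Hence $U_p$ is prosolvable.

If $Q$ is split at $p$ it follows that the image of $U_p$ in $\SL_2(\F_p)$ is a proper subgroup. Its index is at least $p$, since $\SL_2(\F_p)$ is generated by elements of order $p$. Whether or not $Q$ is split, then, the prime $p$ contributes a factor of at least $p-1\ge\sqrt p$. Therefore
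$$
\mathrm{area}(\Delta)\ge\frac{\pi}{12}\sqrt{D/24},
$$
and for large $D$ the claim follows from (\ref{zograf}).
\end{proof}

\subsection{Curves not contained in $Z$}
\label{SS:general}

Let $S$ be a connected Riemann surface, and let $f:S\to X^*$ be a nonconstant holomorphic map whose image is not contained in $Z$. The set $S^\circ=f^{-1}(X^\circ)$ has discrete complement, and on it we have the smooth semipositive form
$$
\sigma=e^{\Phi\circ f}\,f^*\omega .
$$
In a local coordinate $w$ on $S$ write $\sigma=\rho\cdot dd^c|w|^2$. In \S\ref{SS:general} the implied constants may depend on $D$ and $f$.

\begin{Lem}\label{Lem:extension}
The density $\rho$ tends to zero at every point of $S\smallsetminus S^\circ$.
\end{Lem}

\begin{proof}
Let the point in question be $w=0$, and suppose first that its image lies in $X$. The monodromy of a small loop around $w=0$ is an element of $\Gamma/\{\pm1\}$ which fixes a point $z_0\in\B\smallsetminus\B^\circ$ above $f(0)$. By Lemma \ref{Lem:displacement}(b) it has order $m\le6$. After substituting $w=\xi^m$, the map $f$ lifts to a holomorphic map from a disc to $\B$ which takes $0$ to $z_0$. Proposition \ref{Prop:weight}(b) gives $e^{\Phi\circ f}\ll|\xi|^{12}$, and therefore
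$$
\rho\ll|w|^{12/m}\,|w|^{2/m-2}\le|w|^{1/3}.
$$

Now suppose that $f(0)$ is the cusp of $\fn$. The Schwarz lemma, applied on the universal cover of a punctured disc, shows that the density of $f^*\omega$ is $O(|w|^{-2})$. It suffices to prove $e^{\Phi\circ f}\ll|w|^3$.

The stabilizer of $\fn$ in $\Gamma$ acts on $\fn$ and on $\fn^\perp/\fn$ by signs. Its unipotent subgroup $N$ therefore has index at most two modulo $\pm1$. The center of $N$ consists of the maps $1+\lambda p_\fn$ with $\lambda\in\co$ purely imaginary, and so is generated by a translation $\tau\mapsto\tau+i\tau_0$ with $\tau_0\ge1$. The quotient by $N$ of a deep horoball at $\fn$ is a punctured disc bundle over an elliptic curve, on which the square of the fiber norm is $e^{-2\pi h_\fn/\tau_0}$. A neighborhood of the cusp in $X^*$ is obtained by adding the zero section, contracting it, and dividing by a group of order at most two.

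After substituting $w=\xi^2$, the map $f$ thus lifts to the disc bundle and takes $\xi=0$ into the zero section. Hence $e^{-2\pi h_\fn/\tau_0}\ll|\xi|^2=|w|$. By Proposition \ref{Prop:weight}(c),
$$
e^{\Phi\circ f}\ll|w|^{3M\tau_0/\pi}\le|w|^3 .\qedhere
$$
\end{proof}

\begin{Prop}\label{Prop:curvature}
The surface $S$ is not isomorphic to $\C$. If $S$ is compact of genus $g$ then
$$
2g-2\ge(2-M^{-1})\int_Sf^*\omega .
$$
\end{Prop}

\begin{proof}
On a complex geodesic of $\B$ the density $\rho_0$ of $\omega$ satisfies $dd^c\log\rho_0=2\omega$. Holomorphic sectional curvature can only decrease on passing to a complex submanifold, so the density $\rho_0$ of $f^*\omega$ satisfies $dd^c\log\rho_0\ge2f^*\omega$ on $S^\circ$. By Proposition \ref{Prop:weight}(a) we obtain the inequality of currents
\begin{equation}\label{curvature}
dd^c\log\rho\ge(2-M^{-1})f^*\omega
\end{equation}
on $S^\circ$. In particular $\log\rho$ is subharmonic there. By Lemma \ref{Lem:extension} it extends subharmonically across $S\smallsetminus S^\circ$, and (\ref{curvature}) holds on all of $S$.

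If $S$ is compact then the left hand side of (\ref{curvature}) represents the canonical class, and integrating gives the stated inequality. If $S=\C$, note that the right hand side of (\ref{curvature}) is at least $\sigma$, because $\Phi\le0$. Thus $\sigma$ is a continuous pseudo-metric on $\C$ whose curvature is bounded above by a negative constant. The Ahlfors-Schwarz lemma \cite[Chapter 2]{kobayashi} forces $\sigma=0$, contrary to the assumption that $f$ is nonconstant.
\end{proof}

\begin{Prop}\label{Prop:degree}
Every irreducible curve $C\subset X^*$ not contained in $Z$ satisfies $\deg C\ge M/25$.
\end{Prop}

\begin{proof}
Let $f:S\to C$ be the normalization. Suppose that $f(S^\circ)$ is contained in $\Gamma\backslash W$. Then $dd^c(\Phi\circ f)\ge f^*\omega/2$ on $S^\circ$ by Proposition \ref{Prop:weight}(a). As $\Phi\le0$, the function $\Phi\circ f$ extends to a nonconstant subharmonic function on the compact surface $S$, which is impossible. Hence $C$ contains the image of a point $z\notin W$.

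Define $r$ by $e^{2r}=M/6$. By Lemma \ref{Lem:displacement}(a) the open ball of radius $r$ about $z$ injects into $X$. In ball coordinates centered at $z$ it is given by $|\zeta|<R$ with $R=\tanh r$, and $\omega=-dd^c\log(1-|\zeta|^2)$. The preimage $\widetilde C$ of $C$ in this ball is an analytic curve through the origin. As in \cite{HT02}, Stokes' theorem and Lelong's inequality give
$$
\deg C\ge\int_{\widetilde C}\omega=\frac1{1-R^2}\int_{\widetilde C}dd^c|\zeta|^2\ge\frac{R^2}{1-R^2}=\sinh^2r\ge\frac M{24}-\frac12 .
$$
For large $D$ this is at least $M/25$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{BT}]
A curve $C$ which is not special is not contained in $Z$. Part (b) is therefore Proposition \ref{Prop:curvature} applied to its normalization. Combining this with Proposition \ref{Prop:degree} gives $g(C)\ge M/50$, which exceeds $D^{1/300}$ for large $D$. Together with Proposition \ref{Prop:special} this proves (a).

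By Proposition \ref{Prop:curvature} a nonconstant holomorphic map $\C\to X^*$ has image in $Z$, and so lifts to the normalization of a special curve. This is impossible, as that normalization has genus at least two. Part (c) now follows from Brody's theorem \cite[\S 3.6]{kobayashi}: a compact complex space which admits no nonconstant holomorphic map from $\C$ is Kobayashi hyperbolic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{BC1}]
Let $X'$ be the Baily-Borel compactification of $\Gamma'\backslash\B$, and let $Y\to X'$ be its minimal resolution. The map $X'\to X^*$ is finite, so by Theorem \ref{BT} every holomorphic map $\C\to X'$ is constant. Hence every rational, elliptic, or entire curve on $Y$ lies in a fiber of $Y\to X'$. The fibers of a minimal resolution contain no exceptional curve of the first kind, and so $Y$ is a minimal surface.

By the Enriques classification, together with the existence of families of elliptic curves on projective K3 surfaces \cite{BHPV}, the entire curves on a smooth projective surface which is not of general type have Zariski dense union. Therefore $Y$ is of general type.
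\end{proof}

\begin{proof}[Proof of Corollary \ref{BC2}]
Spread $A$ out to an abelian scheme over a dense open subset of the smooth projective curve $S$ of genus $g$. Let $L$ be the first homology of a fiber, with its Riemann form $\psi$. There is a unique Hermitian form on $L$ for which
$$
\psi(y,y')=\mathrm{Tr}_{K/\Q}\big(\langle y,y'\rangle/\sqrt{-D}\big),
$$
and $L$ is self-dual because $\psi$ is unimodular. The form is indefinite, as otherwise $A$ would be isotrivial. After changing its sign if necessary we may assume that it has signature $(2,1)$.

The period map takes values in $X$ and extends to a nonconstant morphism $S\to X^*$, whose image has geometric genus at most $g$. If $D\ge D_0$ then Theorem \ref{BT}(a) gives $g\ge D^{1/300}$.
\end{proof}

\end{document}
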